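\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\vA}{\mathcal{A}}
\newcommand{\vK}{\mathcal{K}}
\newcommand{\vU}{\mathcal{U}}
\newcommand{\Ends}{\operatorname{Ends}}
\newcommand{\Homeo}{\operatorname{Homeo}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\MCG}{\operatorname{MCG}}
\newcommand{\sm}{\setminus}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{quest}{Question}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}

\title{Unicorn continua and imperfect identity components}
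\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a surface is of infinite type exactly when the identity component of its homeomorphism group, or of its diffeomorphism group, fails to be perfect. For surfaces such as the Loch Ness monster and the flute, the obstruction extends to the full homeomorphism group. The natural map from the homology of this group to that of the mapping class group then has uncountable kernel in every positive degree. Both results come from a family of uniformly hyperbolic graphs, which we study by running the unicorn construction on continua.
\end{abstract}

\maketitle

\section{Introduction}

On a surface $\Sigma$ of finite type, every homeomorphism isotopic to the identity is a product of commutators of such homeomorphisms, and the same is true of diffeomorphisms. In other words, the identity components $\Homeo_0(\Sigma)$ and $\Diff_0(\Sigma)$ are perfect. For closed surfaces this goes back to Anderson, Fisher and Thurston \cite{Anderson,Fisher,Thurston}. McDuff \cite{McDuff78} proved it for the interior of a compact manifold of any dimension (see also \cite{Schweitzer}), and Fukui, Rybicki and Yagasaki \cite{FRY} treated the diffeomorphism groups of many other open manifolds, including all those of odd dimension. Each of these results needs some hypothesis on the manifold, and together they leave open a basic question.

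\begin{quest}
Are the groups $\Homeo_0(M)$ and $\Diff_0(M)$ perfect for every connected manifold $M$ without boundary?
\end{quest}

Here no condition is imposed on supports. Our first result says that the answer is no. In dimension two, moreover, the failure of perfectness characterises infinite type.

\begin{thmintro}\label{thmintro:identity}
A surface $\Sigma$ is of infinite type if and only if $\Homeo_0(\Sigma)$ is not perfect, and if and only if $\Diff_0(\Sigma)$ is not perfect. More precisely, for every end $e$ which is not a puncture there is a homomorphism $\Homeo_0(\Sigma)\to\RR$ which is surjective on $\Diff_0(\Sigma)$ and vanishes on all elements that are the identity near $e$.
\end{thmintro}

We know of no earlier example of a connected manifold without boundary for which either group is not perfect. The theorem implies that, for $\Sigma$ of infinite type, $\Homeo_0(\Sigma)$ acts nontrivially on the line and has discontinuous homomorphisms onto $\QQ$. This holds even for the sphere minus a Cantor set, whose full homeomorphism group has the automatic continuity property \cite{Mann}.

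Perfectness is the first case of a more general phenomenon. By theorems of Thurston and McDuff \cite{Thurston,McDuff80}, if $\Sigma$ is of finite type and has negative Euler characteristic, then the contractible group $\Homeo_0(\Sigma)$ is also acyclic as a discrete group. Consequently $\Homeo(\Sigma)\to\MCG(\Sigma)$ induces an isomorphism in homology. For $\Sigma$ of infinite type, $\Homeo_0(\Sigma)$ is still contractible \cite{Yagasaki}, but we show that its homology is uncountable in all positive degrees (Corollary \ref{cor:homology}).

One might hope that this extra homology always disappears in the full homeomorphism group. It does not when the surface has what we call a \emph{dominant} end (Definition \ref{def:dominant}). Examples are all surfaces with exactly one nonplanar end, and all finite-genus surfaces with space of ends $\omega^\alpha+1$, for $\alpha\geq1$ a countable ordinal.

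\begin{thmintro}\label{thmintro:full}
If $\Sigma$ has a dominant end, there is a homomorphism $\Homeo(\Sigma)\to\RR$ which is surjective on $\Homeo_0(\Sigma)$. Moreover, for every $k\geq1$ the kernel of
$$H_k(\Homeo(\Sigma);\QQ)\to H_k(\MCG(\Sigma);\QQ)$$
has the dimension of the continuum.
\end{thmintro}

Both theorems are proved using actions on graphs. The \emph{weight} of a subset of a surface $S$ is the rank of the part of $H_1(S;\QQ)$ that it carries (Definition \ref{def:weight}). Given $p\in S$ and integers $\lambda$ and $M$, the graph $\vK_{\lambda,M}(S,p)$ has a vertex for each continuum of weight $\lambda$ containing $p$. Two vertices are adjacent if their union has weight at most $M$. We show:

\begin{thmintro}\label{thmintro:graph}
Suppose that $\lambda\geq1$ and $3\lambda\leq M<\dim H_1(S;\QQ)$. Then $\vK_{\lambda,M}(S,p)$ is connected and $\delta$-hyperbolic, where $\delta$ is a universal constant. The group of homeomorphisms fixing $p$ acts on it, and some diffeomorphisms isotopic to the identity are loxodromic.
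\end{thmintro}

Our results leave open the question above for manifolds of even dimension at least four. We also do not determine the abelianisations completely, nor do we classify the surfaces satisfying the conclusion of Theorem \ref{thmintro:full}.

\subsection{Relation to earlier work}
The method comes from the work of Fanoni, Ghaswala and McLeay on omnipresent arcs \cite{FGM}. They anchor arcs at ends with finite orbit, and adapt the unicorn paths of Hensel, Przytycki and Webb \cite{HPW} to arcs which may cross infinitely often. This proves hyperbolicity directly on the infinite-type surface, with no reduction to a finite-type piece. Their thin triangles are found by following a third arc from its end until it first meets a unicorn. We keep this scheme, with two changes. Our objects are not taken up to isotopy, and the third object is followed until its intersections with the other two have produced a prescribed amount of homology. The use of homology to control surgeries is reminiscent of Rasmussen's work on nonseparating curves \cite{Rasmussen}.

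Dropping isotopy is the idea behind the fine curve graph of Bowden, Hensel and Webb \cite{BHW}. They showed that for closed surfaces of positive genus the identity component has many quasimorphisms, so that it is perfect but not uniformly perfect; see \cite{Boke,JiaLong} for recent developments. We also follow them in using point-pushing maps, and in telling loxodromic elements apart by a Lipschitz map to a second graph. For Theorem \ref{thmintro:identity} we need quasimorphisms only on finite-type covers of $\Sigma$, and their methods could probably supply these too. For Theorem \ref{thmintro:full} we need actions on which a prescribed large piece of $\Sigma$ has no effect, and this is the purpose of the parameter $\lambda$.

Domat \cite{Domat} was the first to play a sequence of quasimorphisms against an infinite product in a big mapping class group, and the appendix to his paper, written with Dickmann, uses an auxiliary marked point as we do in Section \ref{sec:dominant}. Homomorphisms to a space of sequences, built from quasimorphisms, appear in \cite{CGHMSS}. The passage to higher homology is due to Palmer and Wu \cite{PW}. The homomorphisms used in \cite{Domat,PW}, and in the study of automatic continuity by Bestvina, Domat and Rafi \cite{BDR}, are all defined on groups of mapping classes, so they cannot detect $\Homeo_0(\Sigma)$.

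\subsection{Plan of the paper}
Section \ref{sec:prelim} collects background material, and Section \ref{sec:weights} establishes three properties of weights. In Section \ref{sec:graphs} we define unicorns, prove Theorem \ref{thmintro:graph} and construct quasimorphisms. Theorem \ref{thmintro:identity} is proved in Section \ref{sec:identity} and Theorem \ref{thmintro:full} in Section \ref{sec:dominant}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Surfaces and ends}
Surfaces are connected, orientable, second countable and without boundary. A surface has \emph{finite type} if its fundamental group is finitely generated. \emph{Subsurfaces} are connected, closed as subsets, and have compact boundary.

We write $\Ends(\Sigma)$ for the space of ends; adding it to $\Sigma$ gives the Freudenthal compactification (see \cite{Richards}). A \emph{puncture} is an isolated planar end. A surface has infinite type if and only if some end is not a puncture. As in \cite{FGM}, a \emph{flare surface} is a noncompact subsurface bounded by a single curve. Each end has a basis of neighbourhoods given by flare surfaces, and a homeomorphism is the identity \emph{near} an end if it is the identity on one of these.

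All homeomorphisms preserve orientation. The stabiliser of a point $p$ in $\Homeo(\Sigma)$ is denoted $\Homeo(\Sigma,p)$. The group $\Homeo_0(\Sigma)$ consists of the homeomorphisms isotopic to the identity, $\Diff_0(\Sigma)$ consists of the $C^\infty$ diffeomorphisms smoothly isotopic to the identity, and $\MCG(\Sigma)=\Homeo(\Sigma)/\Homeo_0(\Sigma)$. Groups are regarded as discrete when we take homology.

One direction of Theorem \ref{thmintro:identity} is the following known result.

\begin{thm}[\cite{Anderson,Fisher,Thurston,McDuff78}]\label{thm:finite-type}
If $\Sigma$ is of finite type, then $\Homeo_0(\Sigma)$ and $\Diff_0(\Sigma)$ are perfect.
\end{thm}

We will also use \emph{point-pushing maps}. Let $Y$ be a compact subsurface with $\chi(Y)\leq-2$, and let $\gamma$ be a smooth loop in its interior, based at $q$. Dragging $q$ once along $\gamma$ gives a smooth isotopy from the identity to a diffeomorphism fixing $q$, and this isotopy can be supported in any neighbourhood of $\gamma$. By a theorem of Kra \cite{Kra}, if $\gamma$ fills $Y$ then the resulting mapping class of $Y\sm\{q\}$ is pseudo-Anosov.

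\subsection{Quasimorphisms}
A \emph{homogeneous quasimorphism} on a group $G$ is a function $\Phi:G\to\RR$ satisfying $\Phi(g^n)=n\Phi(g)$ for all $n\in\ZZ$, whose \emph{defect} $\sup_{g,h}|\Phi(gh)-\Phi(g)-\Phi(h)|$ is finite. Such a function is additive on commuting elements.

The next lemma turns a sequence of quasimorphisms into a homomorphism.

\begin{lemma}\label{lem:sequence}
Let $\Phi_1,\Phi_2,\dots$ be homogeneous quasimorphisms on $G$, and let $F:\ZZ^\NN\to G$ be a homomorphism. Suppose there are constants $c_i\neq0$ such that $\Phi_i(F(n))=c_in_i$ for all $i$ and all $n=(n_j)\in\ZZ^\NN$. Then there is a homomorphism $\Theta:G\to\RR$ such that $\Theta\circ F$ is surjective, and $\Theta(g)=0$ whenever $\Phi_i(g)=0$ for all large $i$.
\end{lemma}

\begin{proof}
Multiplying each $\Phi_i$ by a positive constant, we may assume that its defect is at most $1$ and that $|c_i|\leq1$. Then $g\mapsto(\Phi_i(g))_i$ induces a homomorphism to the quotient $\RR^\NN/\ell^\infty$ of all real sequences by the bounded ones. Its composition with $F$ is surjective, since each real number is within $1$ of an integer multiple of $c_i$. Finally, $\RR^\NN/\ell^\infty$ is a $\QQ$-vector space with the cardinality of the continuum, so it is isomorphic to $\RR$ as a group.
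\end{proof}

To reach higher homology we argue as in \cite{PW}.

\begin{lemma}\label{lem:homology}
Let $F:\ZZ^\NN\to G$ and $\Theta:G\to\RR$ be homomorphisms with $\Theta\circ F$ surjective. For every $k\geq1$, the image of $H_k(\ZZ^\NN;\QQ)$ in $H_k(G;\QQ)$ has the dimension of the continuum.
\end{lemma}

\begin{proof}
For a torsion-free abelian group $A$ there is a natural isomorphism $H_k(A;\QQ)\cong\Lambda^k_\QQ(A\otimes\QQ)$ \cite[Theorem V.6.4]{Brown}. Hence $\Theta\circ F$ induces a surjection $H_k(\ZZ^\NN;\QQ)\to\Lambda^k_\QQ\RR$. Both spaces have the dimension of the continuum, and the map factors through $H_k(G;\QQ)$.
\end{proof}

\subsection{Hyperbolic graphs}
Hyperbolicity will be checked with the same criterion as in \cite{FGM}.

\begin{lemma}[Guessing geodesics lemma, {\cite[Proposition 3.1]{Bowditch}}]\label{lem:ggl}
Suppose that to each pair of vertices $x,y$ of a graph we assign a connected subgraph $\vU(x,y)$ containing both. Assume that for some constant $R$:
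\begin{enumerate}
\item $\vU(x,y)$ has diameter at most $R$ whenever $d(x,y)\leq1$;
\item $\vU(x,y)$ lies in the $R$-neighbourhood of $\vU(x,z)\cup\vU(z,y)$ for all $x,y,z$.
\end{enumerate}
Then the graph is $\delta$-hyperbolic for some $\delta$ depending only on $R$.
\end{lemma}

An isometry $g$ of a connected graph is \emph{loxodromic} if $d(x,g^kx)$ grows linearly in $k$. Our quasimorphisms come from the following result.

\begin{thm}[Bestvina--Fujiwara \cite{BF}]\label{thm:BF}
Let $G$ act on a connected hyperbolic graph, and let $g_1,g_2\in G$ be loxodromic. Suppose there is no $R$ such that arbitrarily long segments of a quasi-axis of $g_2$ can be moved by elements of $G$ into the $R$-neighbourhood of a quasi-axis of $g_1$. Then $G$ has a homogeneous quasimorphism which vanishes on all elements with bounded orbits and does not vanish identically on $\langle g_1,g_2\rangle$.
\end{thm}

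In the language of \cite{BF}, the hypothesis implies that $g_1$ and $g_2$ are independent and $g_1\not\sim g_2$. Propositions 2 and 5 there give a counting quasimorphism which is unbounded on the powers of some element of $\langle g_1,g_2\rangle$. A counting quasimorphism is bounded by a multiple of the displacement of a base vertex, so its homogenisation is as stated.

\section{Continua and their weights}\label{sec:weights}
Throughout this section $S$ is a surface. A \emph{continuum} is a nonempty compact connected subset of $S$. For $A\subset S$, let $I(A)$ denote the image of $H_1(A;\QQ)$ in $H_1(S;\QQ)$.

\begin{defn}\label{def:weight}
The \emph{weight} $w(A)$ of a subset $A\subset S$ is the minimum of $\dim I(U)$ over all open sets $U\supset A$.
\end{defn}

Weight is monotone under inclusion, invariant under homeomorphisms of $S$ and finite on compact sets. If $A$ is open, or is a subsurface, or is a subcomplex of a triangulation, then $w(A)=\dim I(A)$. If two subsurfaces intersect in a single common boundary curve, the Mayer--Vietoris sequence shows that the weight of their union is at most the sum of their weights.

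We first record that compact sets can be thickened without changing their weight. Fix a triangulation of $S$. For $K$ compact, let $K^{(n)}$ be the union of the closed simplices of the $n$-th barycentric subdivision which meet $K$. This is a finite subcomplex and a neighbourhood of $K$, and it is connected if $K$ is. Note that $(K\cup K')^{(n)}=K^{(n)}\cup K'^{(n)}$.

\begin{lemma}\label{lem:thicken}
If $K$ is compact, then $w(K^{(n)})=w(K)$ for all large $n$.
\end{lemma}

\begin{proof}
For large $n$, the set $K^{(n)}$ lies in an open set realising the minimum in Definition \ref{def:weight}.
\end{proof}

The second property allows us to travel along a subcomplex as one would along an arc, with the weight changing by at most one at each step.

\begin{lemma}\label{lem:growth}
Let $A\subset K$ be nonempty finite connected subcomplexes of a triangulation of $S$. There are connected subcomplexes $A=A_0\subset A_1\subset\dots\subset A_m=K$ such that
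$$w(A_j\cup B)\leq w(A_{j+1}\cup B)\leq w(A_j\cup B)+1$$
for every $j$ and every subcomplex $B$, possibly empty or infinite, of the same triangulation.
\end{lemma}

\begin{proof}
Add the missing edges of $K$ one at a time, each time choosing one with an endpoint in the part already built. Then add the missing triangles one at a time. At each step $H_1(A_{j+1}\cup B,A_j\cup B;\QQ)$ has dimension at most one.
\end{proof}

We call such a sequence a \emph{growth sequence} from $A$ to $K$. The last property is the source of thin triangles.

\begin{lemma}\label{lem:triple}
If $A$, $B$ and $C$ are connected subcomplexes of a triangulation of $S$ with a common vertex $p$, then
$$w(A\cup B\cup C)\leq w(A\cup B)+w(B\cup C)+w(A\cup C).$$
\end{lemma}

\begin{proof}
An edge loop in $A\cup B\cup C$ is a cyclic concatenation of paths, each lying in one of the three subcomplexes. Close up each of these paths by joining its two endpoints to $p$ inside the same subcomplex. This gives loops in $A$, $B$ or $C$. Their sum differs from the original loop, as a cycle, by one loop for each point of concatenation. That loop is made of the two paths joining the point to $p$, so it lies in the union of two of the subcomplexes. Hence $I(A\cup B\cup C)=I(A\cup B)+I(B\cup C)+I(A\cup C)$.
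\end{proof}

\section{Graphs of continua}\label{sec:graphs}
Fix a surface $S$, a point $p\in S$, and integers $\lambda\geq1$ and $M$ with $3\lambda\leq M<\dim H_1(S;\QQ)$.

\begin{defn}
The vertices of $\vK_{\lambda,M}=\vK_{\lambda,M}(S,p)$ are the continua $K\subset S$ with $p\in K$ and $w(K)=\lambda$. Distinct vertices $K$ and $K'$ are adjacent if $w(K\cup K')\leq M$.
\end{defn}

The group $\Homeo(S,p)$ acts on this graph, and the vertex set does not depend on $M$. By Lemma \ref{lem:growth}, a connected subcomplex which contains $p$ and has weight at least $\lambda$ contains a vertex of the graph. This gives a simple way to recognise bounded orbits.

\begin{lemma}\label{lem:bounded}
Let $Z$ be a connected subcomplex of some triangulation of $S$, with $p\in Z$ and $\lambda\leq w(Z)\leq M$. If $h\in\Homeo(S,p)$ preserves $Z$, then $h$ has an orbit of diameter at most one in $\vK_{\lambda,M}$.
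\end{lemma}

\begin{proof}
The vertices contained in $Z$ form a nonempty $h$-invariant set, and any two of them are adjacent.
\end{proof}

Theorem \ref{thmintro:graph} will follow from Corollary \ref{cor:hyperbolic} and Corollary \ref{cor:loxodromic}.

\subsection{Unicorns}
Fix a triangulation of $S$ having $p$ as a vertex. By a \emph{polyhedron} we mean a finite connected subcomplex of some iterated barycentric subdivision which contains $p$. Any finitely many polyhedra are subcomplexes of a common subdivision. Let $\vK'$ be the full subgraph of $\vK_{\lambda,M}$ spanned by the vertices which are polyhedra.

\begin{lemma}\label{lem:polyhedral}
Every vertex of $\vK_{\lambda,M}$ is at distance at most one from $\vK'$. Any path in $\vK_{\lambda,M}$ with endpoints in $\vK'$ can be replaced by a path in $\vK'$ which has the same endpoints and is no longer.
\end{lemma}

\begin{proof}
If $K$ is a vertex and $n$ is large, Lemma \ref{lem:thicken} shows that $K^{(n)}$ is a vertex of $\vK'$. It contains $K$, so it is equal or adjacent to $K$. Given a path $K_0,\dots,K_m$, replace each interior vertex $K_j$ by $K_j^{(n)}$. The union of two consecutive terms now lies in $(K_j\cup K_{j+1})^{(n)}$, which has weight at most $M$ for large $n$.
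\end{proof}

\begin{defn}
Let $K$ and $K'$ be vertices of $\vK'$. A \emph{unicorn in $K$ and $K'$} is a vertex of the form $A\cup B$, where $A\subset K$ and $B\subset K'$ are polyhedra. We denote by $\vU(K,K')$ the full subgraph of $\vK'$ spanned by these unicorns.
\end{defn}

Since $\{p\}$ is a polyhedron, both $K$ and $K'$ are unicorns. In contrast with \cite{HPW,FGM}, the two halves of a unicorn may intersect many times; we only control the homology that they create.

\begin{lemma}\label{lem:connected}
The graph $\vU(K,K')$ is connected.
\end{lemma}

\begin{proof}
We join an arbitrary unicorn $A\cup B$ to $K$. In a common subdivision, choose growth sequences $A=A_0\subset\dots\subset A_m=K$ and $\{p\}=B_0\subset\dots\subset B_n=B$. For each $i$, let $j(i)$ be the largest index with $w(A_i\cup B_{j(i)})\leq\lambda$. It exists because $w(A_i)\leq w(K)=\lambda$. Set $U_i=A_i\cup B_{j(i)}$.

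Each $U_i$ has weight exactly $\lambda$. Indeed, if $j(i)=n$ then $U_i$ contains $A\cup B$, and otherwise $w(A_i\cup B_{j(i)+1})>\lambda$ and Lemma \ref{lem:growth} applies. So $U_i$ is a unicorn.

As $j(i+1)\leq j(i)$, we have $U_i\cup U_{i+1}=A_{i+1}\cup B_{j(i)}$. This set has weight at most $\lambda+1\leq M$, so $U_i$ and $U_{i+1}$ are equal or adjacent. Finally, $U_0=A\cup B$, while $U_m$ contains $K$ and is therefore equal or adjacent to it.
\end{proof}

\subsection{Uniform hyperbolicity}
We now check the two conditions of the guessing geodesics lemma.

\begin{lemma}\label{lem:thin}
Let $K,K',K''$ be vertices of $\vK'$.
\begin{enumerate}
\item If $K$ and $K'$ are equal or adjacent, then $\vU(K,K')$ has diameter at most one.
\item Every vertex of $\vU(K,K')$ is at distance at most one from $\vU(K,K'')\cup\vU(K'',K')$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the first case all unicorns lie in $K\cup K'$, which has weight at most $M$.

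For the second statement, let $A\cup B$ be a unicorn in $K$ and $K'$. In a common subdivision, choose a growth sequence $\{p\}=C_0\subset\dots\subset C_m=K''$, and consider
$$\max\{w(A\cup C_j),\,w(B\cup C_j)\}.$$
This number is at most $\lambda$ for $j=0$ and at least $\lambda$ for $j=m$, and it increases by at most one at each step. So it equals $\lambda$ for some $j$. By symmetry we may assume that $w(A\cup C_j)=\lambda$, so that $A\cup C_j$ is a unicorn in $K$ and $K''$. Lemma \ref{lem:triple} gives
$$w(A\cup B\cup C_j)\leq3\lambda\leq M,$$
and thus $A\cup C_j$ is equal or adjacent to $A\cup B$.
\end{proof}

By Lemmas \ref{lem:connected} and \ref{lem:thin}, we can apply Lemma \ref{lem:ggl} to $\vK'$ with $R=1$. Together with Lemma \ref{lem:polyhedral}, this yields:

\begin{cor}\label{cor:hyperbolic}
The graph $\vK_{\lambda,M}$ is connected and $\delta$-hyperbolic, where $\delta$ is a universal constant.
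\end{cor}

\subsection{Loxodromic elements}
To bound distances from below, we project to the arc and curve graph of a subsurface which every vertex must cross.

\begin{lemma}\label{lem:loxodromic}
Let $T$ be a subsurface bounded by a single curve, with $p$ in its interior and $w(T)<\lambda$. Let $Y$ be a compact subsurface with $Y\cap T=\partial T$ and $w(Y)>M$. Suppose $g$ is a diffeomorphism supported in the interior of $Y$ which fixes an interior point $q$ of $Y$ and induces a pseudo-Anosov mapping class of $Y\sm\{q\}$. Then $g$ is loxodromic on $\vK_{\lambda,M}$.
\end{lemma}

\begin{proof}
Let $\vA$ be the graph whose vertices are the isotopy classes of essential curves in $Y\sm\{q\}$ and of essential arcs in $Y\sm\{q\}$ with endpoints on $\partial Y$. Endpoints may move along $\partial Y$ during isotopies, and edges correspond to disjointness. This graph is equivariantly quasi-isometric to the curve graph of $Y\sm\{q\}$, so $g$ is loxodromic on $\vA$ by work of Masur and Minsky \cite{MM99,MM00}. For a compact set $K\subset S$, let $\rho(K)$ be the set of vertices of $\vA$ having a representative disjoint from $K$.

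\smallskip
\emph{Step 1: if $w(K)\leq M$, then $\rho(K)$ is nonempty.}
Use a triangulation in which $Y$ is a subcomplex. By Lemma \ref{lem:thicken}, $K$ has a neighbourhood $N$ which is a finite subcomplex of a subdivision and satisfies $w(N)\leq M<w(Y)$. Hence $H_1(N\cap Y;\QQ)\to H_1(Y;\QQ)$ is not surjective, and some nonzero class in $H^1(Y;\ZZ)$ restricts to zero on $N\cap Y$.

Represent this class by a smooth map $u:Y\to S^1$ which is constant near $K\cap Y$. The preimage of a generic point is a properly embedded $1$-manifold disjoint from $K\cup\{q\}$, and by duality it is nonzero in $H_1(Y,\partial Y)$. One of its components is then nonzero in $H_1(Y,\partial Y)$. This component is essential in $Y$, and so also in $Y\sm\{q\}$.

\smallskip
\emph{Step 2: if $K$ is a vertex, then $\rho(K)$ has diameter at most two in $\vA$.}
Let $a$ and $b$ be arcs or curves disjoint from $K$ which represent elements of $\rho(K)$. Let $V$ be the component of $S\sm(a\cup b)$ containing $p$. Then $V$ contains $K$, so $w(V)\geq\lambda>w(T)$. It follows that some loop in $V$ based at $p$ cannot be homotoped into $T$.

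Make this loop transverse to $\partial Y$, and consider its excursions out of $T$. One of them either reaches a component of $\partial Y$ other than $\partial T$, or stays in $Y$ and is not homotopic there into $\partial T$ relative to its endpoints. In both cases we obtain a path in $Y\sm(a\cup b)$, with endpoints on $\partial Y$, which is not homotopic in $Y$ into $\partial Y$ relative to its endpoints.

The component $W$ of $Y\sm(a\cup b)$ containing this path is a surface with boundary $W\cap\partial Y$. The fundamental group of $W$, based at a boundary point, is generated by simple loops. Therefore any path in $W$ with endpoints on the boundary is homotopic to a concatenation of properly embedded arcs and paths in the boundary. For our path, one of these arcs must be essential in $Y$. After a small perturbation it misses $q$, and it gives a vertex of $\vA$ at distance at most one from both $a$ and $b$.

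\smallskip
If $K$ and $K'$ are adjacent vertices, then $\rho(K)\cap\rho(K')$ contains $\rho(K\cup K')$, which is nonempty by Step 1. Now let $K$ be any vertex and let $a\in\rho(K)$. Since $g^ka\in\rho(g^kK)$, applying Step 2 along a geodesic gives
$$d_\vA(a,g^ka)\leq2\,d(K,g^kK)+2.$$
The left-hand side grows linearly in $k$, so $g$ is loxodromic.
\end{proof}

We can take $T$ to be a small disk around $p$, and $Y$ any large enough compact subsurface of the closure of $S\sm T$ containing $\partial T$. Note that $\chi(Y)=1-\dim H_1(Y;\QQ)\leq1-w(Y)\leq-3$, so Kra's theorem applies to $Y$.

\begin{cor}\label{cor:loxodromic}
Some point-pushing map in $\Homeo(S,p)\cap\Diff_0(S)$ is loxodromic on $\vK_{\lambda,M}$.
\end{cor}

This completes the proof of Theorem \ref{thmintro:graph}.

\subsection{Quasimorphisms attached to a subsurface}
The following proposition is all that we will need from this section. It is proved by comparing the graphs for two values of $M$.

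\begin{prop}\label{prop:quasimorphism}
Let $T\subset S$ be a subsurface bounded by a single curve, with $p$ in its interior and $w(T)<\lambda$. Let $Y$ be a compact subsurface with $Y\cap T=\partial T$ and $w(Y)>4\lambda$. Let $E\subset S$ be closed and totally disconnected. Then there are a homogeneous quasimorphism $\Phi$ on $\Homeo(S,p)$ and a diffeomorphism $f$ such that:
\begin{enumerate}
\item $\Phi(h)=0$ whenever $h$ is the identity on $Y$;
\item $f$ is joined to the identity by a smooth isotopy supported in a compact subset of $\operatorname{int}(Y)\sm E$;
\item $\Phi(f)\neq0$.
\end{enumerate}
\end{prop}

\begin{proof}
Triangulate $S$ so that $T$ and $Y$ are subcomplexes, and choose a growth sequence from $\partial T$ to $Y$. Since $w(\partial T)\leq1$, some term has weight $3\lambda+1$. Let $Y_1$ be a regular neighbourhood of this term in $Y$. Then $Y_1\cap T=\partial T$, $w(Y_1)=3\lambda+1$, and
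$$\lambda\leq w(T\cup Y_1)\leq(\lambda-1)+(3\lambda+1)=4\lambda.$$

Let $g_1$ and $g_2$ be point-pushing maps along loops which fill $Y_1$ and $Y$ respectively, supported in the interiors of these subsurfaces. A closed totally disconnected set does not separate any connected open subset of a surface, so the loops can be chosen disjoint from $E$. We may then assume that every element of $\langle g_1,g_2\rangle$ satisfies (2).

Let $d$ and $d'$ be the metrics of $\vK_{\lambda,3\lambda}$ and $\vK_{\lambda,4\lambda}$. They are defined on the same vertex set, both are invariant under $\Homeo(S,p)$, and $d'\leq d$. By Lemma \ref{lem:loxodromic}, $g_1$ is loxodromic for $d$, and $g_2$ is loxodromic for both $d$ and $d'$. On the other hand $g_1$ preserves $T\cup Y_1$, so by Lemma \ref{lem:bounded} its orbits are bounded for $d'$.

Consequently, the $R$-neighbourhood of a quasi-axis of $g_1$ in $\vK_{\lambda,3\lambda}$ has finite $d'$-diameter for every $R$. Long segments of a quasi-axis of $g_2$, and all their translates, have arbitrarily large $d'$-diameter. So Theorem \ref{thm:BF} applies to the action on $\vK_{\lambda,3\lambda}$. It gives a homogeneous quasimorphism $\Phi$, vanishing on elements with bounded orbits, and an element $f\in\langle g_1,g_2\rangle$ with $\Phi(f)\neq0$.

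It remains to check (1). By Lemma \ref{lem:growth}, some term $B$ of our growth sequence satisfies $w(T\cup B)=\lambda$. If $h\in\Homeo(S,p)$ is the identity on $Y$, then it fixes $\partial T$ and $p$, so it preserves $T$. Thus it preserves $T\cup B$, and has bounded orbits by Lemma \ref{lem:bounded}.
\end{proof}

\section{The identity component}\label{sec:identity}
The group $\Homeo_0(\Sigma)$ fixes no point and preserves no proper subsurface of $\Sigma$. However, it lifts to every cover of an infinite-type surface, and the lifts fix all the ends of the cover. One of these ends will play the role of $p$. We begin by choosing the covers.

\begin{lemma}\label{lem:spheres}
Let $e$ be an end of $\Sigma$ which is not a puncture. There are pairwise disjoint, $\pi_1$-injective, compact seven-holed spheres $Y_1,Y_2,\dots$ in $\Sigma$ such that every neighbourhood of $e$ contains all but finitely many of them.
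\end{lemma}

\begin{proof}
Being of infinite type, $\Sigma$ is cut by a locally finite family of disjoint essential curves into pairs of pants, where we allow punctures in place of boundary curves. Since $e$ is not a puncture, a ray going out to $e$ eventually leaves each pair of pants. Erasing repetitions, we obtain distinct pairs of pants $P_1,P_2,\dots$ converging to $e$, with $P_j$ and $P_{j+1}$ sharing a curve for each $j$.

Glue $P_{5i-4},\dots,P_{5i}$ along four curves joining consecutive ones, and remove open collars of all the remaining boundary curves and punctures. The result is a compact seven-holed sphere $Y_i$. None of its boundary curves is contractible in $\Sigma$, so it is $\pi_1$-injective.
\end{proof}

\begin{lemma}\label{lem:cover}
Let $\Sigma$ be of infinite type and let $Y\subset\Sigma$ be a $\pi_1$-injective compact seven-holed sphere. There are a homogeneous quasimorphism $\Psi$ on $\Homeo_0(\Sigma)$ and a diffeomorphism $f$, joined to the identity by a smooth isotopy supported in the interior of $Y$, such that $\Psi(f)\neq0$, and $\Psi(h)=0$ whenever $h$ is the identity on $Y$.
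\end{lemma}

\begin{proof}
The group $\Gamma=\pi_1(\Sigma)$ is free and nonabelian, and acts on the universal cover $\tilde\Sigma$. Given $h\in\Homeo_0(\Sigma)$, lifting an isotopy from the identity gives a lift $\tilde h$ which commutes with $\Gamma$. Such a lift is unique because $\Gamma$ has trivial centre. So $h\mapsto\tilde h$ is a homomorphism.

Let $\Gamma_Y<\Gamma$ be the stabiliser of a component $\tilde Y$ of the preimage of $Y$. The cover $\tilde\Sigma/\Gamma_Y$ consists of a homeomorphic lift $\hat Y$ of $Y$ together with seven annuli. Compactify one of the annuli by a point $p$, turning it into a closed disk $T$, and call the resulting six-punctured sphere $S$. Each $\tilde h$ descends to a homeomorphism of the cover which is isotopic to the identity, and hence fixes every end. Extending it over $p$, we get a homomorphism
$$\Homeo_0(\Sigma)\to\Homeo(S,p),\qquad h\mapsto\hat h.$$

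In $S$ we have $w(T)=0$ and $w(\hat Y)=5$. So we can apply Proposition \ref{prop:quasimorphism} to $T$ and $\hat Y$, with $\lambda=1$ and $E=\emptyset$. Let $\Phi$ and $f'$ be the quasimorphism and diffeomorphism that it provides, and set $\Psi(h)=\Phi(\hat h)$.

Suppose that $h$ is the identity on $Y$. Then $\tilde h$ agrees on $\tilde Y$ with a deck transformation $\gamma$. Since $\tilde h$ commutes with $\Gamma_Y$, so does $\gamma$. A nonabelian subgroup of a free group has trivial centraliser, so $\gamma$ is trivial. Thus $\hat h$ is the identity on $\hat Y$, and $\Psi(h)=0$.

Finally, copy $f'$ and its isotopy from $\hat Y$ to $Y$, and extend by the identity to obtain $f\in\Diff_0(\Sigma)$. Lifting the isotopy shows that $\hat f$ agrees with $f'$ on $\hat Y$. Hence $\hat f=f'r$, where $r$ is the identity on $\hat Y$ and so commutes with $f'$. We conclude that $\Psi(f)=\Phi(f')+\Phi(r)=\Phi(f')\neq0$.
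\end{proof}

\begin{proof}[Proof of Theorem \ref{thmintro:identity}]
Surfaces of finite type are covered by Theorem \ref{thm:finite-type}. Every other surface has an end $e$ which is not a puncture, so it is enough to prove the last statement.

Let $Y_1,Y_2,\dots$ be given by Lemma \ref{lem:spheres}, and let $\Psi_i$ and $f_i$ be given by Lemma \ref{lem:cover} applied to $Y_i$. The $Y_i$ are disjoint and form a locally finite family, so we can perform isotopies in all of them at once. We thus have a homomorphism
$$F:\ZZ^\NN\to\Diff_0(\Sigma),\qquad F(n)=\prod_jf_j^{n_j}.$$
For each $i$, the element $F(n)$ is the product of $f_i^{n_i}$ and a commuting element of $\Diff_0(\Sigma)$ which is the identity on $Y_i$. Therefore $\Psi_i(F(n))=n_i\Psi_i(f_i)$, and Lemma \ref{lem:sequence} gives a homomorphism $\Theta:\Homeo_0(\Sigma)\to\RR$ with $\Theta\circ F$ surjective.

If $h$ is the identity near $e$, then it is the identity on $Y_i$ for all large $i$. So $\Psi_i(h)=0$ for all large $i$, and $\Theta(h)=0$.
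\end{proof}

Both identity components have the cardinality of the continuum, so Lemma \ref{lem:homology} also gives:

\begin{cor}\label{cor:homology}
If $\Sigma$ is of infinite type, then $H_k(\Homeo_0(\Sigma);\QQ)$ and $H_k(\Diff_0(\Sigma);\QQ)$ have the dimension of the continuum for every $k\geq1$.
\end{cor}

\section{Dominant ends}\label{sec:dominant}
The homomorphisms of the previous section need not extend to the full homeomorphism group.

\begin{eg}
Let $\Sigma$ be the sphere minus a Cantor set. By \cite{Mann}, every homomorphism from $\Homeo(\Sigma)$ to the discrete group $\QQ$ is continuous, and hence trivial on $\Homeo_0(\Sigma)$. Since the $\QQ$-linear maps $\RR\to\QQ$ separate points, the same is true of every homomorphism to $\RR$. By \cite{BDR}, this argument applies to all stable surfaces whose ends are telescoping.
\end{eg}

Some hypothesis is therefore needed in Theorem \ref{thmintro:full}. Ours asks for a fixed end near which almost all of the topology of some kind is concentrated.

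\begin{defn}\label{def:dominant}
An end $e$ of $\Sigma$ is \emph{dominant} if it is fixed by $\MCG(\Sigma)$, all other ends are planar, and one of the following holds:
\begin{enumerate}
\item $e$ is nonplanar;
\item every neighbourhood of $e$ in $\Ends(\Sigma)$ contains all but finitely many points of some infinite $\MCG(\Sigma)$-orbit, which may depend on the neighbourhood.
\end{enumerate}
\end{defn}

\begin{eg}
If a surface has exactly one nonplanar end, that end is dominant. Suppose instead that $\Sigma$ has finite genus and $\Ends(\Sigma)\cong\omega^\alpha+1$ with $\alpha\geq1$, and let $e$ be the unique end of highest Cantor--Bendixson rank. The complement of a proper clopen neighbourhood of $e$ is compact, so its points have a highest rank, attained finitely many times. The ends of $\Sigma$ of this rank form an infinite orbit, and so $e$ is dominant.
\end{eg}

The next lemma takes the place of Lemma \ref{lem:cover}.

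\begin{lemma}\label{lem:shell}
Let $e$ be a dominant end of $\Sigma$, let $X$ be a flare surface which is a neighbourhood of $e$, and let $p\in\Sigma\sm X$. There are a smaller flare neighbourhood $X'$ of $e$, a homogeneous quasimorphism $\Psi$ on $\Homeo(\Sigma,p)$, and a homeomorphism $f$ such that:
\begin{enumerate}
\item $\Psi(h)=0$ whenever $h$ is the identity on $X\sm X'$;
\item $f$ is joined to the identity by an isotopy supported in a compact subset of $\operatorname{int}(X)\sm X'$;
\item $\Psi(f)\neq0$.
\end{enumerate}
These properties persist if $X'$ is made smaller.
\end{lemma}

\begin{proof}
If $e$ is nonplanar, let $P=\{e\}$. Otherwise, choose an infinite orbit $O$ all but finitely many of whose points are ends of $X$, and let $P=\overline O\cup\{e\}$. In both cases $P$ is closed and invariant, contains all nonplanar ends, and has only finitely many points which are not ends of $X$.

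Let $S$ be the complement of $P$ in the Freudenthal compactification of $\Sigma$. The ends outside $P$ are planar, so $S$ is a surface, and $E=S\sm\Sigma$ is a closed totally disconnected subset of it. As $P$ is invariant, homeomorphisms of $\Sigma$ extend uniquely to $S$. The surface $S$ has infinite genus or infinitely many ends, so $H_1(S;\QQ)$ is infinite-dimensional.

Let $T$ be the closure of $\Sigma\sm X$ in $S$. It is bounded by the curve $\partial X$ and has finitely many ends, all planar, so its weight in $S$ is finite. Set $\lambda=w(T)+1$. The other side of $\partial X$ must have infinite weight, so it contains a compact subsurface $Y$ of $S$ with $Y\cap T=\partial T$ and $w(Y)>4\lambda$.

Apply Proposition \ref{prop:quasimorphism} to $T$, $Y$ and $E$, and let $\Psi$ be the pullback of $\Phi$ to $\Homeo(\Sigma,p)$. The isotopy that the proposition provides is supported away from $E$, so it restricts to $\Sigma$. Since $Y$ is compact and does not contain $e$, we can choose $X'\subset X$ disjoint from $Y$. If $h$ is the identity on $X\sm X'$, then its extension is the identity on $Y\sm E$, and hence on $Y$. So $\Psi(h)=0$.
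\end{proof}

\begin{proof}[Proof of Theorem \ref{thmintro:full}]
Let $e$ be a dominant end. Choose a flare neighbourhood $X_1$ of $e$ and a point $p\notin X_1$. Applying Lemma \ref{lem:shell} repeatedly, we obtain a basis $X_1\supset X_2\supset\cdots$ of flare neighbourhoods of $e$, together with quasimorphisms $\Psi_i$ and homeomorphisms $f_i$ associated to the pairs $(X_i,X_{i+1})$.

The isotopies of the $f_i$ have disjoint supports which form a locally finite family. So $F(n)=\prod_jf_j^{n_j}$ defines a homomorphism from $\ZZ^\NN$ to $\Homeo_0(\Sigma)\cap\Homeo(\Sigma,p)$, and as before $\Psi_i(F(n))=n_i\Psi_i(f_i)$. Lemma \ref{lem:sequence} gives a homomorphism $\Theta:\Homeo(\Sigma,p)\to\RR$ with $\Theta\circ F$ surjective.

We now remove the dependence on $p$. Let $N$ be the group of homeomorphisms of $\Sigma$ which are the identity near $e$. It is normal in $\Homeo(\Sigma)$ because $e$ is fixed, and it acts transitively on $\Sigma$. Hence
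$$\Homeo(\Sigma)/N\cong\Homeo(\Sigma,p)/\bigl(N\cap\Homeo(\Sigma,p)\bigr).$$
An element of $N\cap\Homeo(\Sigma,p)$ is the identity on $X_i$ for all large $i$, so $\Theta$ vanishes on it. Therefore $\Theta$ extends to a homomorphism $\Homeo(\Sigma)\to\RR$. The extension is surjective on the image of $F$, and so on $\Homeo_0(\Sigma)$.

By Lemma \ref{lem:homology}, the image of $H_k(\ZZ^\NN;\QQ)$ in $H_k(\Homeo(\Sigma);\QQ)$ has the dimension of the continuum for every $k\geq1$. The composition of $F$ with $\Homeo(\Sigma)\to\MCG(\Sigma)$ is trivial, so this image lies in the kernel of the map to $H_k(\MCG(\Sigma);\QQ)$. The kernel cannot have larger dimension, since $\Homeo(\Sigma)$ has the cardinality of the continuum.
\end{proof}

\begin{thebibliography}{CGHMSS22}

\bibitem[And58]{Anderson}
R.~D. Anderson, \emph{The algebraic simplicity of certain groups of homeomorphisms}, Amer. J. Math. \textbf{80} (1958).

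\bibitem[BDR24]{BDR}
M.~Bestvina, G.~Domat and K.~Rafi, \emph{Classification of stable surfaces with respect to automatic continuity}, arXiv:2411.12927.

\bibitem[BF02]{BF}
M.~Bestvina and K.~Fujiwara, \emph{Bounded cohomology of subgroups of mapping class groups}, Geom. Topol. \textbf{6} (2002).

\bibitem[BHW22]{BHW}
J.~Bowden, S.~Hensel and R.~Webb, \emph{Quasi-morphisms on surface diffeomorphism groups}, J. Amer. Math. Soc. \textbf{35} (2022).

\bibitem[B\"ok26]{Boke}
L.~B\"oke, \emph{Non-orientable surfaces have stably unbounded homeomorphism group}, arXiv:2602.10707.

\bibitem[Bow14]{Bowditch}
B.~H. Bowditch, \emph{Uniform hyperbolicity of the curve graphs}, Pacific J. Math. \textbf{269} (2014).

\bibitem[Bro82]{Brown}
K.~S. Brown, \emph{Cohomology of groups}, Graduate Texts in Mathematics 87, Springer, 1982.

\bibitem[CGHMSS22]{CGHMSS}
D.~Cristofaro-Gardiner, V.~Humili\`ere, C.~Y. Mak, S.~Seyfaddini and I.~Smith, \emph{Subleading asymptotics of link spectral invariants and homeomorphism groups of surfaces}, arXiv:2206.10749.

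\bibitem[Dom22]{Domat}
G.~Domat, \emph{Big pure mapping class groups are never perfect}, with an appendix with R.~Dickmann, Math. Res. Lett. \textbf{29} (2022).

\bibitem[FGM20]{FGM}
F.~Fanoni, T.~Ghaswala and A.~McLeay, \emph{Homeomorphic subsurfaces and the omnipresent arcs}, arXiv:2003.04750.

\bibitem[Fis60]{Fisher}
G.~M. Fisher, \emph{On the group of all homeomorphisms of a manifold}, Trans. Amer. Math. Soc. \textbf{97} (1960).

\bibitem[FRY19]{FRY}
K.~Fukui, T.~Rybicki and T.~Yagasaki, \emph{The uniform perfectness of diffeomorphism groups of open manifolds}, preprint, 2019.

\bibitem[HPW15]{HPW}
S.~Hensel, P.~Przytycki and R.~Webb, \emph{1-slim triangles and uniform hyperbolicity for arc graphs and curve graphs}, J. Eur. Math. Soc. \textbf{17} (2015).

\bibitem[JL26]{JiaLong}
Y.~Jia and Y.~Long, \emph{Fine projection complex and subsurface homeomorphisms with positive stable commutator length}, arXiv:2604.12974.

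\bibitem[Kra81]{Kra}
I.~Kra, \emph{On the Nielsen--Thurston--Bers type of some self-maps of Riemann surfaces}, Acta Math. \textbf{146} (1981).

\bibitem[Man24]{Mann}
K.~Mann, \emph{Automatic continuity for homeomorphism groups and big mapping class groups}, Michigan Math. J. \textbf{74} (2024).

\bibitem[McD78]{McDuff78}
D.~McDuff, \emph{The lattice of normal subgroups of the group of diffeomorphisms or homeomorphisms of an open manifold}, J. London Math. Soc. (2) \textbf{18} (1978).

\bibitem[McD80]{McDuff80}
D.~McDuff, \emph{The homology of some groups of diffeomorphisms}, Comment. Math. Helv. \textbf{55} (1980).

\bibitem[MM99]{MM99}
H.~Masur and Y.~Minsky, \emph{Geometry of the complex of curves I: Hyperbolicity}, Invent. Math. \textbf{138} (1999).

\bibitem[MM00]{MM00}
H.~Masur and Y.~Minsky, \emph{Geometry of the complex of curves II: Hierarchical structure}, Geom. Funct. Anal. \textbf{10} (2000).

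\bibitem[PW24]{PW}
M.~Palmer and X.~Wu, \emph{Big mapping class groups with uncountable integral homology}, Doc. Math. \textbf{29} (2024).

\bibitem[Ras20]{Rasmussen}
A.~J. Rasmussen, \emph{Uniform hyperbolicity of the graphs of nonseparating curves via bicorn curves}, Proc. Amer. Math. Soc. \textbf{148} (2020).

\bibitem[Ric63]{Richards}
I.~Richards, \emph{On the classification of noncompact surfaces}, Trans. Amer. Math. Soc. \textbf{106} (1963).

\bibitem[Sch11]{Schweitzer}
P.~A. Schweitzer, \emph{Normal subgroups of diffeomorphism and homeomorphism groups of $\RR^n$ and other open manifolds}, Ergodic Theory Dynam. Systems \textbf{31} (2011).

\bibitem[Thu74]{Thurston}
W.~Thurston, \emph{Foliations and groups of diffeomorphisms}, Bull. Amer. Math. Soc. \textbf{80} (1974).

\bibitem[Yag00]{Yagasaki}
T.~Yagasaki, \emph{Homotopy types of homeomorphism groups of noncompact 2-manifolds}, Topology Appl. \textbf{108} (2000).

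\end{thebibliography}

\end{document}
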